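\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\X}{\mathcal X}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\inv}{Inv}
\DeclareMathOperator{\sym}{Sym}
\DeclareMathOperator{\St}{St}

\begin{document}
\title{Bases and schurity of primitive coherent configurations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a primitive coherent configuration of degree $n$ that is stable under the Weisfeiler--Leman algorithm of a suitable dimension $O(\log^{18}n)$ is schurian. Moreover, it is a Cameron scheme or has a base of size $O(\log^{18}n)$. In particular, Babai's conjecture on individualization and refinement holds for all schurian primitive configurations, with a polylogarithmic bound. Without any regularity assumption, we prove the bound $O(\log^3n)$ whenever the largest valency is bounded away from $n$. This covers all primitive antisymmetric configurations.
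\end{abstract}
\maketitle

\section{Introduction}

Let $\X$ be a coherent configuration of degree $n$ (the definitions are recalled in Section~\ref{s2}). A set of points is a \emph{base} of $\X$ if individualizing these points and taking the coherent closure gives the complete configuration. Write $b(\X)$ for the least size of a base. If $\X=\inv(G)$ is the configuration of a permutation group $G$, then
\begin{equation}\label{e11}
b(G)\le b(\X),
\end{equation}
where $b(G)$ is the usual base size.

Babai \cite{B81} used this inequality to bound the orders of primitive groups. He proved that $b(\X)=O(\sqrt n\log n)$ for every nontrivial primitive $\X$. Sun and Wilmes \cite{SW} improved this to $O(n^{1/3}\log^{4/3}n)$, with explicit exceptions. Babai conjectured that a small number of points suffices unless $\X$ is a Cameron scheme (see the introduction of \cite{SW}, and \cite[Conjecture~12.1]{B18} for the version on automorphism groups). Eberhard \cite{Eb} found nonschurian counterexamples and proposed to enlarge the list of exceptions.

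The conjecture is a problem even for schurian configurations. The classification of finite simple groups gives $b(G)=O(\log n)$ for primitive groups other than Cameron groups \cite{Ca,Li}. But this says nothing about the right-hand side of \eqref{e11}, because individualizing points can destroy schurity. For primitive groups of odd order, Ponomarenko \cite{Po} proved that $b(\inv(G))\le3$, and deduced a polynomial-time schurity test for antisymmetric configurations.

We treat both questions, the size of a base and the recognition of schurity, for arbitrary primitive configurations. Call $\X$ \emph{$m$-regular} if the $(m-1)$-dimensional Weisfeiler--Leman algorithm splits none of its basic relations. A schurian configuration is $m$-regular for all $m$. Throughout the paper,
\[
\ell=\lceil\log_2n\rceil,\qquad n\ge2.
\]

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. Let $\X$ be a primitive coherent configuration of degree $n$ that is $m$-regular for $m=C\ell^{18}$. Then $\X$ is schurian. Moreover, $\X$ is a Cameron scheme or $b(\X)\le m$.
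\end{theorem}

\begin{corollary}\label{group}
If $G$ is a primitive group of degree $n$, then $\inv(G)$ is a Cameron scheme or $b(\inv(G))=O(\log^{18}n)$.
\end{corollary}

\begin{corollary}\label{graph}
Apply the Weisfeiler--Leman algorithm of dimension $C\ell^{18}$ to a colored digraph on $n$ vertices. If the resulting partition of the pairs of vertices is a primitive configuration, then its classes are the orbits of the automorphism group on pairs.
\end{corollary}

Thus, for primitive configurations, regularity in polylogarithmic dimension forces symmetry. Without primitivity, a dimension linear in $n$ is needed \cite{CFI,EP}, even for tournaments \cite{GN}. Eberhard's examples show that regularity cannot be omitted from Theorem~\ref{main}. The bound in Corollary~\ref{group} is optimal up to the exponent, since $\mathrm{Sp}(2d,2)$ acting on nonzero vectors has base size $2d>\log_2n$. We have not tried to optimize the exponent.

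Our second theorem needs no regularity assumption. Let $n_{\max}$ denote the largest valency of $\X$.

\begin{theorem}\label{dense}
For every primitive coherent configuration $\X$ of degree $n$,
\[
b(\X)\le\Bigl\lceil 96\,\ell^3\,\frac{n}{n-n_{\max}}\Bigr\rceil .
\]
\end{theorem}

\begin{corollary}\label{anti}
Every primitive antisymmetric coherent configuration, schurian or not, has a base of size at most $192\,\ell^3$.
\end{corollary}

Theorem~\ref{dense} gives a quasipolynomial bound on $|\aut(\X)|$ whenever $n/(n-n_{\max})$ is polylogarithmic. So the conjecture of Babai, as revised by Eberhard, holds in this range. We do not settle it for nonschurian configurations with $n_{\max}$ closer to $n$. Nor do we obtain a polynomial-time isomorphism test for all tournaments, the problem that motivated \cite{Po}.

The proofs use neither the classification of finite simple groups nor the Feit--Thompson theorem. Section~\ref{s2} contains the preliminaries. In Section~\ref{s3} we show that a balanced family of colorings yields a small base. Here we combine Babai's random distinguishing sets \cite{B81}, the entropy increments of Kaimanovich and Vershik \cite{KV}, and an argument of Petridis \cite{Pe}. Sections~\ref{s4}--\ref{s6} show that if no balanced family exists, then $\X$ is a Cameron scheme. Section~\ref{s4} adapts ideas from Babai's Split-or-Johnson routine and Design Lemma \cite{B16,He}. Those tools find a Johnson structure on part of the point set, depending on the individualized points. The main new step, in Section~\ref{s5}, removes this dependence. The results above are deduced in Section~\ref{s7}.

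\medskip
\noindent{\bf Notation.} For a relation $r$, we write $r^*$ for its transpose, $\alpha r$ for the set of $r$-neighbors of $\alpha$, and $Br$ for the union of the sets $\alpha r$ with $\alpha\in B$. The composition of $r$ and $s$ is $rs$. The \emph{density} of $r\subset U\times V$ is $|r|/(|U||V|)$. For tuples of points, $|y|$ is the length of $y$, $yz$ is the concatenation, and $z\supset y$ means that every entry of $y$ occurs in $z$. The indicator vector of a set $\Sigma$ is $\mathbf 1_\Sigma$.

\section{Coherent configurations}\label{s2}

The facts in this section are standard; see \cite{CP,CFI}.

\subsection{Definitions}
A \emph{coherent configuration} $\X=(\Omega,S)$ is a partition $S$ of $\Omega^2$ into \emph{basic relations} with three properties: the diagonal is a union of them, $S$ is closed under transposition, and for $r,s\in S$ the number $|\alpha r\cap\beta s^*|$ depends only on the basic relation $r(\alpha,\beta)$ containing $(\alpha,\beta)$. A \emph{relation of $\X$} is a union of basic relations. A \emph{fiber} is a set whose diagonal is a basic relation.

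If $\Omega$ is a fiber, then $\X$ is a \emph{scheme}, and each of its relations $r$ has a valency $n_r=|\alpha r|$. A scheme is \emph{primitive} if each non-diagonal basic relation is connected. It is \emph{antisymmetric} if no such relation is symmetric. The configuration $\inv(G)$ consists of the orbits of $G$ on pairs, and configurations of this form are \emph{schurian}.

A \emph{fission} of $\X$ is a coherent configuration refining it. A family of sets is a \emph{generalized base} \cite{Po} if the smallest fission in which these sets are unions of fibers is \emph{complete}, that is, has only singleton fibers. For a tuple $y$, let $\X_y$ be the smallest fission in which every entry of $y$ is a fiber.

\subsection{Definable sets}
A \emph{$y$-set} is the set of classes of an equivalence relation, on a subset of $\Omega$, that is a relation of $\X_y$. Let $U,V$ be $y$-sets. A function on $U\times V$ is \emph{$y$-definable} if its lift to $\Omega^2$, extended by zero, is constant on the basic relations of $\X_y$. Definable relations and subsets are defined through their indicator functions. Transposes, matrix products and level sets of definable functions are definable. Definable subsets and quotients of $y$-sets are $y$-sets.

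A \emph{$y$-fiber} is a nonempty $y$-set with no proper nonempty definable subset. A definable relation between $y$-fibers $U$ and $V$ is biregular. The minimal nonempty ones are called \emph{basic}, and they partition $U\times V$. A $y$-fiber $V$ is a \emph{clique} if the pairs of its distinct elements form one basic relation.

If $z\supset y$, then everything $y$-definable is $z$-definable. To \emph{fix} $v\in V$ means to append to the tuple a point of the class $v$. This makes $\{v\}$ definable.

\subsection{Regularity}
Two tuples of the same length at most $m$ are \emph{conjugate} if they satisfy the same formulas of the $m$-variable counting logic in the vocabulary $S$. By \cite{CFI}, $\X$ is $m$-regular if and only if any two pairs in the same basic relation are conjugate. Let $y$ and $y'$ be conjugate.

\begin{enumerate}
\item[(R1)] If $|y|+j\le m$, there is a bijection $z\mapsto z'$ of $\Omega^j$ such that $yz$ is conjugate to $y'z'$.
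\item[(R2)] If $|y|+3\le m$, there is a unique bijection between the basic relations of $\X_y$ and $\X_{y'}$ that preserves the intersection numbers, fixes the relations of $\X$, and takes the entries of $y$ to those of $y'$. So every $y$-definable object has a \emph{copy} over $y'$ with the same numerical parameters.
\item[(R3)] Suppose that $\X$ is $m$-regular, $|y|+3\le m$, and $M$ is a $y$-definable function on $\Omega^2$. Then the mean of the copies of $M$, over all conjugates of $y$, is constant on each basic relation of $\X$.
\end{enumerate}
The last two facts hold because each relation of $\X_y$ is defined from $y$ by a formula with three further variables.

\subsection{Cameron schemes}
Let $H\le\sym(p)$ be transitive, and let $q>2d$. The group $\sym(q)\wr H$ acts on the $p$-tuples of $d$-subsets of a $q$-set. Its configuration is called a \emph{Cameron scheme}. The case $p=d=1$ is the trivial scheme.

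We will use Gottlieb's theorem \cite{Go}: if $j\le d\le q-j$, then a real function on the $j$-subsets of a $q$-set is determined by its sums over the $j$-subsets of each $d$-subset.

\section{Balanced colorings}\label{s3}

Let $\X=(\Omega,S)$ be a scheme. A \emph{system of colorings} is a finite nonempty family of surjections $c_\lambda:\Omega\to I$ such that, for all $r\in S$ and $i,j\in I$:
\begin{enumerate}
\item[(C1)] the number of $\beta\in\alpha r$ with $c_\lambda(\beta)=j$ is the same for all $\lambda$ and $\alpha$ with $c_\lambda(\alpha)=i$;
\item[(C2)] the number of $\lambda$ with $c_\lambda(\alpha)=i$ and $c_\lambda(\beta)=j$ is the same for all $(\alpha,\beta)\in r$.
\end{enumerate}
By (C1), the number $\pi_i=|c_\lambda^{-1}(i)|/n$ does not depend on $\lambda$. Let $D(\alpha,\beta)$ be the proportion of $\lambda$ with $c_\lambda(\alpha)\ne c_\lambda(\beta)$. This is a pseudometric, and by (C2) it is constant on basic relations.

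\begin{lemma}\label{cover}
For every $\delta>0$ there is a set $J\subset I$ with $\sum_{j\in J}\pi_j<8\ell\delta$ and the following property. If $D(\alpha,\beta)\le\delta$ and $c_\lambda(\alpha)\ne c_\lambda(\beta)$, then one of these two colors belongs to $J$.
\end{lemma}

\begin{proof}
Join distinct colors $i,j$ if $c_\lambda(\alpha)=i$ and $c_\lambda(\beta)=j$ for some $\lambda,\alpha,\beta$ with $D(\alpha,\beta)\le\delta$. For each such ordered pair fix a witness and put $r_{ij}=r(\alpha,\beta)$. Choose weights $x_{ij}=x_{ji}\ge0$ on the edges with $\sum_jx_{ij}\le\pi_i$ for all $i$, so that $x=\sum_{i,j}x_{ij}$ is maximal. Let $J$ be the set of $i$ for which equality holds. By maximality $J$ meets every edge, and $\sum_{j\in J}\pi_j\le x$. Suppose, for a contradiction, that $x\ge8\ell\delta$.

Define a random walk on $\Omega$ as follows. From $\alpha$, choose $(i,j)$ with probability $x_{ij}/x$, and move to a uniform point of $\alpha r_{ij}$. By (C1), the probability $e_i$ that a step from a point of color $i$ changes the color depends only on $i$. Every step has $D$-length at most $\delta$, so $\sum_i\pi_ie_i\le\delta$.

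Run the walk $\alpha_0,\alpha_1,\dots$ from a fixed point $\alpha_0$. If $(i,j)$ is used in the first step, choose at random, independently of the later steps, an index $\lambda$ with $c_\lambda(\alpha_0)=i$ and $c_\lambda(\alpha_1)=j$. It exists by (C2). Each of these two colors takes the value $i'$ with probability at most $\pi_{i'}/x$.

Let $1\le t\le2\ell$, and let $\beta_t$ be a copy of $\alpha_t$ that is independent of $(\alpha_1,\lambda)$. Each of the events
\[
c_\lambda(\alpha_t)\ne c_\lambda(\alpha_1)\qquad\text{and}\qquad c_\lambda(\beta_t)\ne c_\lambda(\alpha_0)
\]
has probability at most $t\sum_i\pi_ie_i/x\le1/4$. So $c_\lambda(\alpha_0)$ equals $c_\lambda(\alpha_t)$ with probability at most $1/4$, and equals $c_\lambda(\beta_t)$ with probability at least $3/4$. Given $\alpha_1$, the index $\lambda$ is independent of $\alpha_t$ and of $\beta_t$. Hence the laws of $(\alpha_1,\alpha_t)$ and $(\alpha_1,\beta_t)$ are at total variation distance at least $1/2$. By Pinsker's inequality, the mutual information of $\alpha_1$ and $\alpha_t$ is at least $1/2$ (with natural logarithms).

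Since $\X$ is a scheme, the entropy $h_t$ of the walk after $t$ steps does not depend on the starting point. So this mutual information equals $h_t-h_{t-1}$. Summing over $t$ gives $h_{2\ell}\ge\ell>\ln n$, which is impossible.
\end{proof}

The next lemma is a version of Petridis's inequality \cite{Pe} for schemes.

\begin{lemma}\label{shape}
Let $e$ be a relation of $\X$ containing the diagonal. There is a nonempty relation $x\subset e^{\ell-1}$ of $\X$ such that $|Bxe|\le2|Bx|$ for all $B\subset\Omega$.
\end{lemma}

\begin{proof}
Since $2^\ell\ge n$, we have $n_{e^{j+1}}\le2n_{e^j}$ for some $0\le j<\ell$. Choose a nonempty relation $x\subset e^j$ of $\X$ minimizing $K=n_{xe}/n_x$. Then $K\le2$.

We claim that $|Ye|\ge K|Y|$ for every point $\beta$ and every $Y\subset\beta x$. For $u\in S$ put $f(u)=|Y\cap\beta u|/n_u$. If $v\in S$ and $v\subset ue$, then $e$ induces a nonempty biregular graph between $\beta u$ and $\beta v$. Hence $|Ye\cap\beta v|\ge f(u)n_v$. Let $x_\theta$ be the union of all $u$ with $f(u)>\theta$. Then
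\[
|Ye|\ge\int_0^1n_{x_\theta e}\,d\theta\ge K\int_0^1n_{x_\theta}\,d\theta=K|Y|.
\]

Now add a point $\beta$ to a set $B$, and put $Y=\beta x\cap Bx$. Then $|Bx|$ increases by $n_x-|Y|$. The number $|Bxe|$ increases by at most $n_{xe}-|Ye|\le K(n_x-|Y|)$. The lemma follows by induction on $|B|$.
\end{proof}

\begin{theorem}\label{balanced}
Let $\X$ be primitive and $\eta>0$. Suppose that a system of colorings satisfies $\pi_i\le1-\eta$ for all $i$. Then the color classes of some $\lceil96\ell^3/\eta\rceil$ colorings of the system form a generalized base of $\X$.
\end{theorem}

\begin{proof}
Put $\varepsilon=\eta/(48\ell^2)$, and let $e$ be the relation $D\le\varepsilon$. Choose $\lceil2\ell/\varepsilon\rceil$ colorings independently at random. A pair outside $e$ is separated by none of them with probability at most $\exp(-2\ell)<n^{-2}$. So we can fix a choice that separates all such pairs. Suppose that the corresponding fission has two distinct points $\beta_0,\beta_1$ in one fiber. Put $s=r(\beta_0,\beta_1)$.

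Let $u\in S$. The sets $\beta_0u$ and $\beta_1u$ meet the same fibers, and any two points of a fiber are $e$-related. Hence $\beta_0u\subset\beta_1ue$. This says that every $v\in S$ with $\beta_0u\cap\beta_1v\ne\varnothing$ is contained in $ue$, which is a condition on intersection numbers. Therefore, with $x$ as in Lemma~\ref{shape},
\begin{equation}\label{slide}
\beta x\subset\beta'xe\qquad\text{for all }(\beta,\beta')\in s.
\end{equation}

Apply Lemma~\ref{cover} with $\delta=2\ell\varepsilon$. Fix one coloring, and let $Z$ be the set of points with colors in $J$. Then $|Z|<\eta n/3$. Put $B=\{\beta:\beta x\subset Z\}$. By (C1), both $B$ and $Bxe$ are unions of color classes.

Let $F$ be a color class outside $Z$. Since $|F|+|Z|<n$, there is another class $F'$ outside $Z$. Each set $\beta x$ has $D$-diameter at most $2(\ell-1)\varepsilon$, so it cannot meet both $F$ and $F'$. Some of these sets meet $F$, and some meet $F'$. As $s$ is regular and connected, it is strongly connected. So there is $(\beta,\beta')\in s$ such that $\beta x$ meets $F$ and $\beta'x$ does not.

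By \eqref{slide}, $\beta'xe$ meets $F$. Hence every point of $\beta'x$ is within distance $\delta$ of $F$, and lies outside $F$. By Lemma~\ref{cover} it belongs to $Z$. Thus $\beta'\in B$. So $Bxe$ meets $F$, and therefore contains $F$.

We have shown that $\Omega\setminus Z\subset Bxe$. Consequently $n-|Z|\le2|Bx|\le2|Z|$, contrary to $|Z|<n/3$.
\end{proof}

\section{Frames}\label{s4}

In Sections~\ref{s4}--\ref{s6}, $n$ is larger than a suitable absolute constant,
\[
\eta=\ell^{-4},\qquad L=\ell^{11},
\]
and $\X$ is a primitive $m$-regular scheme with $m\ge2L$. We assume that
\begin{equation}\label{H}
\X_y\text{ has a fiber }\Delta_y\text{ of size at least }(1-\eta)n\text{ whenever }|y|\le L.
\end{equation}
All tuples that we construct have length less than $L$.

\subsection{Solid fibers}
Let $U$ be a $y$-fiber and $z\supset y$. If $U$ contains a $z$-fiber with at least $(1-\eta)|U|$ elements, we denote it by $U_z$. Call $U$ \emph{solid} if $|U|>1$ and $U_z$ exists for all $z\supset y$ with $|z|\le L$. In this case each $U_z$ is a solid $z$-fiber. By \eqref{H}, every $\Delta_y$ is solid.

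Let $U$ be a solid $y$-fiber and $V$ any $y$-fiber. If $z$ is obtained by fixing $v\in V$, then $U_z\times\{v\}$ lies in one basic relation. So $U\times V$ contains a basic relation of density at least $1-\eta$. We call it \emph{dense} and denote its complement by $N(U,V)$. Every definable relation of density less than $1-\eta$ lies in $N(U,V)$.

We say that $V$ is a \emph{frame} of $U$ if $N=N(U,V)$ is nonempty. The \emph{degree} of the frame is $d=|uN|$, and $d\le\eta|V|$. Elements related by $N$ are called \emph{neighbors}. Note that $U$ is a frame of itself. Each $v\in V$ has at most $\eta|U|$ neighbors in $U$. Therefore, for $z\supset y$,
\begin{equation}\label{restr}
\text{any $z$-fiber in $V$ that meets $U_zN$ is a frame of $U_z$.}
\end{equation}

\begin{lemma}\label{solid}
Let $U$ be a solid $y$-fiber, and let a clique $V$ be a frame of $U$ of degree $d\le\ell$. Put $N=N(U,V)$. Then $V$ is solid, and $U_zN\subset V_z$ for all $z\supset y$. Moreover, every frame $T$ of $V_z$ is a frame of $U_z$, and $N(U_z,T)$ contains the restriction to $U_z$ of $N\,N(V_z,T)$.
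\end{lemma}

\begin{proof}
Let $V'\subset V$ be a $z$-fiber meeting $U_zN$. Put $c=|uN\cap V'|$ for $u\in U_z$, and $x=|V'|/|V|$. Counting the pairs in $N$ gives $|x-c/d|\le\eta$.

Suppose that $c<d$. Choose $u\in U$ uniformly, and then an ordered pair of distinct neighbors of $u$. As $V$ is a clique, this pair is uniform among the pairs of distinct elements of $V$. The probability that both entries lie in $V'$ is thus within $1/|V|\le\eta$ of $x^2$. It is also within $\eta$ of $c(c-1)/(d(d-1))$. Hence
\[
\frac1{d^2}\le\frac{c(d-c)}{d^2(d-1)}=\frac{c^2}{d^2}-\frac{c(c-1)}{d(d-1)}\le4\eta,
\]
which is false. So $c=d$ and $x\ge1-\eta$.

Finally, the composite relation in the statement is nonempty and $z$-definable, and its density is at most $\ell\eta<1-\eta$.
\end{proof}

\subsection{Independent families}
A family of $y$-fibers $V_1,\dots,V_p$, each of size at least $1/\eta$, is \emph{independent} if the following holds for all $z\supset y$ with $|z|\le|y|+\ell$. Each $V_{i,z}=(V_i)_z$ exists and is a clique, and $V_{i,z}\times V_{j,z}$ is basic for $i\ne j$.

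\begin{lemma}\label{chain}
Let $V_1,\dots,V_p$ be independent, and let $F$ be a $y$-fiber. For each $i$, let $N_i\subset F\times V_i$ be $y$-definable, with $|\gamma N_i|=d_i\le|V_i|/2$. Then $\sum_id_i\le\ell$. Moreover, the tuples $(\gamma N_1,\dots,\gamma N_p)$ with $\gamma\in F$ make up a proportion at least $1-\ell^2\eta$ of $\prod_i\binom{V_i}{d_i}$.
\end{lemma}

\begin{proof}
Put $h=\min\{\ell+1,\sum_id_i\}$. Fix indices $i_1,\dots,i_h$ among which each $i$ occurs at most $d_i$ times. Choose $\gamma\in F$ uniformly. Then choose each $v_j$ uniformly among the elements of $\gamma N_{i_j}$ not chosen before. The probability of given admissible values of some of the $v_j$ is proportional to the number of points of $F$ related to all of them.

Let $z_j$ be obtained from $y$ by fixing $v_1,\dots,v_j$, and write $W_j^k$ for $V_{i_k,z_j}$. Thus $W_0^k=V_{i_k}$ and $W_j^k\subset W_{j-1}^k$. Call the sequence \emph{good} if $v_k\in W_{k-1}^k$ for all $k$.

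Condition on $v_1,\dots,v_{j-1}$. The law of $v_j$ is $z_{j-1}$-definable, so it is constant on $W_{j-1}^j$. Hence each good sequence has probability at most $(1-\eta)^{-h}/\prod_j|V_{i_j}|$.

For $k>j$, the conditional law of $(v_j,v_k)$ is also $z_{j-1}$-definable. By independence it is constant on $W_{j-1}^j\times W_{j-1}^k$, with the diagonal removed if $i_j=i_k$. So the event
\[
v_j\in W_{j-1}^j\quad\text{and}\quad v_k\in W_{j-1}^k\setminus W_j^k
\]
has probability at most $2\eta$. If the sequence is not good, one of these events occurs: take the least $j$ such that $v_k\notin W_j^k$ for some $k>j$. Thus the sequence is good with probability at least $1-h(h-1)\eta$.

It follows that at least $(1-h^2\eta)\prod_j|V_{i_j}|$ sequences occur. On the other hand, at most $n\prod_jd_{i_j}\le n2^{-h}\prod_j|V_{i_j}|$ sequences occur. This excludes $h=\ell+1$. So $h=\sum_id_i$. Each tuple $(\gamma N_i)_i$ then accounts for $\prod_id_i!$ sequences, and the second statement follows.
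\end{proof}

\subsection{Small frames}
Call a solid $y$-fiber $V$ \emph{stable up to $h$} if, for all $z\supset y$ with $|z|\le h$, the fiber $V_z$ has no frame of size at most $|V|/2$.

\begin{lemma}\label{minimal}
Let $V$ be a frame of a solid $y$-fiber $U$. Suppose that, for all $z\supset y$ with $|z|\le h$, the fiber $U_z$ has no frame of size at most $|V|/2$. Then $V_z$ exists and is a clique for $|z|<h$. If $h>|y|+\ell$, then $V$ has degree at most $\ell$, is solid, and is stable up to $h$.
\end{lemma}

\begin{proof}
Let $|z|<h$ and $N=N(U,V)$. By \eqref{restr}, each $z$-fiber meeting $U_zN$ has more than $|V|/2$ elements. So there is only one such fiber. It receives a proportion at least $1-\eta$ of the pairs in $N$, and hence it is $V_z$.

Suppose that $V_z$ is not a clique. Then it carries a non-diagonal basic relation $r$ of valency at most $|V|/2$. Put $N'=N(U_z,V_z)$.

If $N'r\subset N'$, then each set $uN'$ is a union of connected components of $r$. The set of components is then a frame of $U_z$ of size at most $|V|/2$, a contradiction. Otherwise $N'r$ contains the dense relation. Let $z'$ be obtained from $z$ by fixing some $v\in V_z$. Then $uN'$ meets $vr^*$ for every $u\in U_{z'}$. By \eqref{restr}, the set $vr^*$ contains a frame of $U_{z'}$, again a contradiction.

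If $h>|y|+\ell$, the family consisting of $V$ alone is independent. The remaining statements follow from Lemmas~\ref{chain} and~\ref{solid}.
\end{proof}

Taking $U=V$, we see that if $V$ is stable up to $h$, then $V_z$ is a clique for $|z|<h$.

\begin{lemma}\label{link}
Let $V,V'$ be solid $z$-fibers that are stable up to $|z|+1$. Then $V\times V'$ is basic, or there is a $z$-definable bijection between $V$ and $V'$.
\end{lemma}

\begin{proof}
Assume that $|V'|\le|V|$ and that $N=N(V,V')$ is nonempty. Suppose that two distinct elements of $V$ have a common neighbor. Then any two do, because $V$ is a clique. After fixing $v\in V$, we find by \eqref{restr} a frame inside $vN$. This contradicts stability, as $|vN|\le\eta|V|$. So the sets $vN$ are disjoint and nonempty, and $N$ is a bijection.
\end{proof}

\begin{lemma}\label{many}
Let $U_1,\dots,U_R$ be solid $y$-fibers, where $R\le\ell^4$ and $|y|\le\ell^8$. There are a tuple $z\supset y$ with $|z|\le|y|+4R^2\ell^2$ and an independent family of $z$-fibers with the following property. For each $i$, some member of the family is a frame of $U_{i,z}$ and is no larger than any frame of $U_i$.
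\end{lemma}

\begin{proof}
Let $m_i(z)$ be the least size of a frame of $U_{i,z}$. By \eqref{restr}, it does not increase when $z$ is extended. Put $g=(R+2)\ell$. As long as some $m_i$ can be reduced to at most half its value by appending at most $g$ points, append them. This happens at most $R\ell$ times. Let $z_0$ be the resulting tuple, and let $V_i$ be a smallest frame of $U_{i,z_0}$. By Lemma~\ref{minimal}, each $V_i$ is solid and stable up to $|z_0|+g$.

For $z\supset z_0$ with $|z|<|z_0|+g$, call $i$ and $j$ equivalent if there is a $z$-definable bijection between $V_{i,z}$ and $V_{j,z}$. Equivalent indices stay equivalent when $z$ is extended. As long as the number of classes can be reduced by appending at most $\ell$ points, append them. This happens at most $R-1$ times. For the final tuple $z$, take one fiber $V_{i,z}$ from each class. By Lemmas~\ref{minimal} and~\ref{link}, this family is independent. Finally, $R\ell g+R\ell\le4R^2\ell^2$.
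\end{proof}

\section{Frames and the dominant relation}\label{s5}

Let $\omega$ be the dense basic relation in $\Omega\times\Omega$. It is symmetric, and $n_\omega\ge(1-\eta)n$. The following lemma connects frames, which depend on a tuple, with the scheme $\X$ itself.

\begin{lemma}\label{key}
Let $|y|\le\ell^4$, and let a clique $V$ be a frame of $\Delta_y$ of degree at most $\ell$. If $\alpha,\beta\in\Delta_y$ have a common neighbor in $V$, then $(\alpha,\beta)\notin\omega$.
\end{lemma}

\begin{proof}
Suppose otherwise, and let $u\subset\omega$ be the basic relation of $\X_y$ containing $(\alpha,\beta)$. Every pair in $u$ has a common neighbor in $V$. Let $A$ be the adjacency matrix of $u$ divided by its valency, and put $M=(A+A^T)/2$. This matrix is symmetric and nonnegative. Its row sums are $1$ on $\Delta_y$ and $0$ elsewhere. By (R3), the mean $\overline M$ of its copies is constant on $\omega$ and zero elsewhere. So the entries of $\overline M$ are at most $2/n$.

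Put $R=\ell^4$. Choose conjugates $y_1,\dots,y_R$ of $y$ independently and uniformly, and let $M_i$ and $V_i$ be the copies of $M$ and $V$. We have $\|M_i-\overline M\|\le2$. By the matrix Hoeffding inequality \cite[Theorem~1.3]{Tr}, the largest eigenvalue of $R^{-1}\sum_iM_i-\overline M$ exceeds $a>0$ with probability at most $n\exp(-Ra^2/32)$. Take $a=1/(4\ell)$. Then we can fix the $y_i$ so that
\begin{equation}\label{mix}
\frac1R\sum_i\mathbf 1_\Sigma^TM_i\mathbf 1_\Sigma\le\Bigl(2\eta+\frac1{4\ell}\Bigr)|\Sigma|\qquad\text{whenever }|\Sigma|\le\eta n.
\end{equation}

The $V_i$ are solid by Lemma~\ref{solid}. Apply Lemma~\ref{many} to their large fibers over the tuple $y_1\cdots y_R$. We obtain a tuple $z$ and an independent family $T_1,\dots,T_p$. For $x$ in the disjoint union of the $T_j$, let $\Sigma_x$ be the set of neighbors of $x$ in $\Delta_z$. Then $|\Sigma_x|\le\eta n$. By Lemma~\ref{chain}, $\sum_x|\Sigma_x|\le\ell n$. So \eqref{mix} gives
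\[
\frac1R\sum_i\sum_x\mathbf 1_{\Sigma_x}^TM_i\mathbf 1_{\Sigma_x}<\frac n2.
\]

Now let $\gamma,\gamma'\in\Delta_z$ with $M_i(\gamma,\gamma')>0$. These points have a common neighbor $v\in V_i$. By Lemma~\ref{solid}, $v\in V_{i,z}$. So $v$ has a neighbor $x$ in some $T_j$, and by the same lemma $\gamma,\gamma'\in\Sigma_x$. Hence, for every $i$,
\[
\sum_x\mathbf 1_{\Sigma_x}^TM_i\mathbf 1_{\Sigma_x}\ge\mathbf 1_{\Delta_z}^TM_i\mathbf 1_{\Delta_z}\ge(1-3\eta)n,
\]
a contradiction.
\end{proof}

\begin{lemma}\label{rigid}
Let $|y|\le\ell^4/4$, and let a clique $V$ be a frame of $\Delta_y$ of degree $d\le\ell$. Put $N=N(\Delta_y,V)$. Then:
\begin{enumerate}
\item $V$ is stable up to $\ell^4/2$;
\item $N(\Delta_z,V_z)=N\cap(\Delta_z\times V_z)$ for all $z\supset y$ with $|z|\le\ell^4/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\gamma\in\Delta_y$ and $v\in V$, consider the proportion of $\gamma'\in vN^*$ with $(\gamma,\gamma')\notin\omega$. This function is $y$-definable, and its mean is at most $\eta/(1-\eta)$. So on the dense relation it is at most $2\eta$. For $z\supset y$ and $v\in V_z$, Lemma~\ref{solid} gives
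\begin{equation}\label{star}
|vN^*\cap\Delta_z|=d|\Delta_z|/|V_z|\ge(1-\eta)|vN^*|.
\end{equation}
Together these two estimates show the following.
\begin{itemize}
\item[($*$)] If $\gamma\in\Delta_z$, $v\in V_z$ and $(\gamma,v)\notin N$, then $(\gamma,\gamma')\in\omega$ for some $\gamma'\in vN^*\cap\Delta_z$.
\end{itemize}

Suppose that (1) fails. By Lemma~\ref{many} with $R=1$, there is $z$ with $|z|\le\ell^4$ such that $V_z$ has a frame $T$ of size at most $|V|/2$, and $T$ alone forms an independent family. By Lemmas~\ref{solid} and~\ref{chain}, the clique $T$ is a frame of $\Delta_z$ of degree at most $\ell$.

Since $|T|<|V_z|$, two distinct elements $v,v'\in V_z$ have a common neighbor $x\in T$. As $V$ is a clique, $|vN^*\cap v'N^*|\le\eta|v'N^*|$. So by \eqref{star} there is $\gamma\in\Delta_z$ that is $N$-related to $v'$ but not to $v$. Take $\gamma'$ as in ($*$). By Lemma~\ref{solid}, both $\gamma$ and $\gamma'$ are neighbors of $x$. This contradicts Lemma~\ref{key}.

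Now let $z$ be as in (2). By (1), $V_z$ alone forms an independent family. So it is a clique and a frame of $\Delta_z$ of degree at most $\ell$. The relation $N(\Delta_z,V_z)$ contains the restriction of $N$. If it contained another pair $(\gamma,v)$, then the points $\gamma,\gamma'$ in ($*$) would have the common neighbor $v$, contrary to Lemma~\ref{key}.
\end{proof}

\begin{theorem}\label{model}
There are a tuple $w$ with $|w|\le4\ell^3$ and frames $V_1,\dots,V_p$ of $\Delta_w$, all of the same degree $d$, such that $1\le pd\le\ell$ and $|V_i|\le2|V_j|$ for all $i,j$. Regard them as disjoint sets, and let $\sigma_w(\alpha)$ be the set of all neighbors of $\alpha\in\Delta_w$ in them. Then:
\begin{enumerate}
\item the family $V_{1,z},\dots,V_{p,z}$ is independent for all $z\supset w$ with $|z|\le|w|+\ell+1$;
\item there is a function $\kappa$ on $\Omega^2$, constant on the basic relations of $\X$, such that $\kappa(\alpha,\beta)=|\sigma_w(\alpha)\cap\sigma_w(\beta)|$ for all $\alpha,\beta\in\Delta_w$.
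\end{enumerate}
\end{theorem}

\begin{proof}
Apply Lemma~\ref{many} with $R=1$ to $\Omega$. Together with Lemma~\ref{chain}, it gives a tuple $y$ with $|y|\le4\ell^2$ and a clique $V$ that is a frame of $\Delta_y$ of degree $d\le\ell$. Lemma~\ref{rigid} applies to $V$ and to all its copies.

Let $y',y''$ be conjugates of $y$. Denote by $V',V''$ and $N',N''$ the copies of $V$ and $N(\Delta_y,V)$. Write $y'\sim y''$ if $V'_{z_0}\times V''_{z_0}$ is not basic, where $z_0=y'y''$.

Let $z\supset z_0$ with $|z|\le\ell^4/4$, and suppose that $V'_z\times V''_z$ is not basic. By Lemma~\ref{link} there is a $z$-definable bijection $f:V'_z\to V''_z$. It preserves the dense relation with $\Delta_z$. So Lemma~\ref{rigid}(2) gives
\begin{equation}\label{match}
f(\gamma N')=\gamma N''\qquad\text{for all }\gamma\in\Delta_z.
\end{equation}
Consider the number of common neighbors in $\Delta_{z_0}$ of $v'\in V'_{z_0}$ and $v''\in V''_{z_0}$, divided by the number of neighbors of $v'$ in $\Delta_{z_0}$. This function is $z_0$-definable and has mean at most $\eta$. By \eqref{star} and \eqref{match}, it is at least $1-\eta$ when $v''=f(v')$. Hence $y'\sim y''$. Conversely, if $y'\sim y''$, the bijection over $z_0$ restricts to one over $z$.

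It follows that $\sim$ is an equivalence relation. Moreover, any $p\le\ell+1$ pairwise inequivalent conjugates give an independent family over their concatenation. By Lemma~\ref{chain}, $pd\le\ell$. So the number $p$ of classes satisfies this bound. Let $w$ be the concatenation of a system of representatives. Let $V_1,\dots,V_p$ be the large $w$-fibers of the corresponding copies of $V$. Then (1) holds.

By (R2), any conjugate $w'$ of $w$ also consists of $p$ pairwise inequivalent conjugates of $y$. So it is again a system of representatives. By \eqref{match},
\[
|\sigma_w(\alpha)\cap\sigma_w(\beta)|=|\sigma_{w'}(\alpha)\cap\sigma_{w'}(\beta)|\qquad\text{for all }\alpha,\beta\in\Delta_{ww'}.
\]
Let $u\subset\Delta_w^2$ be a basic relation of $\X_w$, and let $j$ be the value of the left-hand side on $u$. For each $w'$, a proportion at least $1-2\eta$ of the pairs in $u$ lie in $\Delta_{ww'}^2$. So for some $(\alpha,\beta)\in u$, more than half of the conjugates $w'$ satisfy $\alpha,\beta\in\Delta_{w'}$ and $|\sigma_{w'}(\alpha)\cap\sigma_{w'}(\beta)|=j$. By (R3), this proportion depends only on $j$ and $r(\alpha,\beta)$. Hence $j$ is determined by the basic relation of $\X$ containing $u$. Every basic relation of $\X$ meets $\Delta_w^2$, because $|\Delta_w|>n/2$. This proves (2).
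\end{proof}

\section{Recognition of Cameron schemes}\label{s6}

Keep the notation of Theorem~\ref{model}, and put $k=pd$. A \emph{model} is a copy of $(\Delta_w,V_1,\dots,V_p,\sigma_w)$ over a conjugate of $w$. By (R2), Theorem~\ref{model}(2) holds in every model with the same $\kappa$. We use the same letters for any model. We say that a model \emph{contains} the points of its set $\Delta_w$.

\begin{lemma}\label{local}
Any $\ell^3$ points are contained in a common model. In each model, $\sigma_w$ is injective. Moreover, for $\alpha\in\Delta_w$ and any $i$, at most $|V_i|/4$ of the sets obtained from $\sigma_w(\alpha)$ by replacing one element by another element of the same frame lie outside $\sigma_w(\Delta_w)$.
\end{lemma}

\begin{proof}
By (R3), each point is missed by a proportion at most $\eta$ of the models. This gives the first statement. It implies that $\kappa=k$ defines an equivalence relation, which is a relation of $\X$. This relation is not $\Omega^2$, so by primitivity it is the diagonal. Thus $\sigma_w$ is injective.

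The replacements define a regular graph on $\prod_i\binom{V_i}{d}$, of valency at most $2\ell|V_i|$. By Lemma~\ref{chain}, $\sigma_w(\Delta_w)$ contains a proportion at least $1-\ell^2\eta$ of its vertices. So the mean number of missing neighbors of $\sigma_w(\alpha)$ is at most $4\ell^3\eta|V_i|\le|V_i|/4$. This number is the same for all $\alpha\in\Delta_w$, because the number of $\beta\in\Delta_w$ with $\kappa(\alpha,\beta)=k-1$ is.
\end{proof}

\subsection{Atoms}
A \emph{pencil} is a tuple $P=(\alpha_0,\dots,\alpha_{k+1})$ of points with $\kappa(\alpha_i,\alpha_j)=k-1$ for all $i\ne j$. It determines the set
\[
\St(P)=\{\gamma\in\Omega:\ \kappa(\alpha_0,\gamma)>\min_j\kappa(\alpha_j,\gamma)\}.
\]
Call these sets \emph{atoms}, and let $\Gamma$ be the set of all atoms. Let $\sigma(\alpha)$ be the set of atoms containing $\alpha$.

\begin{lemma}\label{atoms}
There is a partition of $\Gamma$ into classes $\Gamma_1,\dots,\Gamma_p$ such that every set $\sigma(\alpha)$ has exactly $d$ atoms in each class. In each model, after renumbering, $V_i$ can be identified with a subset of $\Gamma_i$ so that $\sigma_w=\sigma$ on $\Delta_w$. In particular, $\sigma$ is injective and $\kappa(\alpha,\beta)=|\sigma(\alpha)\cap\sigma(\beta)|$ for all $\alpha,\beta$.
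\end{lemma}

\begin{proof}
Take a model containing a pencil $P$. The $k+2$ sets $\sigma_w(\alpha_j)$ have size $k$ and pairwise meet in $k-1$ elements. So they share a set of size $k-1$, and each has one further element. Let $a(P)$ be the further element of $\sigma_w(\alpha_0)$. For $\gamma\in\Delta_w$, the set $\sigma_w(\gamma)$ misses at least one of the further elements. Hence
\begin{equation}\label{petal}
\gamma\in\St(P)\iff a(P)\in\sigma_w(\gamma).
\end{equation}

Suppose that the model also contains a pencil $P'=(\alpha'_0,\alpha'_1,\dots)$. By \eqref{petal}, $a(P)=a(P')$ if and only if $\alpha'_0\in\St(P)$ and $\alpha'_1\notin\St(P)$. This condition does not depend on the model, and it holds when $\St(P)=\St(P')$. Conversely, if it holds, apply \eqref{petal} in a model containing $P$, $P'$ and an arbitrary point $\gamma$. This gives $\St(P)=\St(P')$.

By Lemma~\ref{local}, every element of every $V_i$ has the form $a(P)$. So the $V_i$ embed disjointly in $\Gamma$, and $\sigma_w(\alpha)\subset\sigma(\alpha)$ for $\alpha\in\Delta_w$. No point lies in $k+1$ atoms, as one sees in a model containing the point and $k+1$ pencils. Thus $\sigma_w=\sigma$ on $\Delta_w$.

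Call atoms $a,b$ \emph{adjacent} if $\sigma(\alpha)\setminus\sigma(\beta)=\{a\}$ and $\sigma(\beta)\setminus\sigma(\alpha)=\{b\}$ for some points $\alpha,\beta$. In a model containing these two points, $a$ and $b$ lie in the same $V_i$. Write $a\approx b$ if some atom is adjacent to both. By Lemma~\ref{local}, each element of $V_i$ is adjacent to more than half of $V_i$. So any two elements of $V_i$ are $\approx$-related.

Passing to a model that contains the witnessing points, we see that $\approx$ is an equivalence relation. It has at most $p$ classes, since any $p+1$ atoms occur in one model. Finally, take a model containing a given point $\alpha$ and witnesses for all $\approx$-related pairs in $\sigma(\alpha)$. On $\sigma(\alpha)$, the relation $\approx$ coincides with the partition into the frames of this model. So $\sigma(\alpha)$ meets exactly $p$ classes, each in $d$ atoms. In any model, therefore, distinct frames lie in distinct classes.
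\end{proof}

An atom is named by a pencil, and incidence and equality of atoms are quantifier-free conditions on pencils. Call a property or a function \emph{canonical} if it is defined by quantifying and counting over points and atoms, with $O(\ell)$ of them in use at a time. Such a definition needs $O(\ell^2)$ variables. So by (R1), a canonical property or function of a pair of points is constant on each basic relation of $\X$. The relation $\approx$ is canonical.

\begin{lemma}\label{full}
The following statements hold.
\begin{enumerate}
\item If $f(\alpha,b)$ is a canonical real function of a point and an atom, then $f(\alpha,\cdot)$ is constant on each set $\Gamma_i\setminus\sigma(\alpha)$.
\item In each model, the incidence relation between $\Omega$ and $V_i$ is $w$-definable.
\item The map $\sigma$ is a bijection from $\Omega$ onto $\prod_i\binom{\Gamma_i}{d}$.
\end{enumerate}
\end{lemma}

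\begin{proof}
Take a model, and let $T(b,c)$ be the number of $\gamma\in\Delta_w$ with $b,c\in\sigma(\gamma)$. Let $b\in V_i$. Then $T(b,b)=T_0$, and $T(b,c)=T_1<T_0$ for the other $c\in V_i$. For $c\notin V_i$, the number $T(b,c)$ does not depend on $b$. Hence
\begin{equation}\label{design}
\sum_{\gamma\in\Delta_w:\ b\in\sigma(\gamma)}\ \sum_{c\in\sigma(\gamma)}f(\alpha,c)=(T_0-T_1)f(\alpha,b)+g_i(\alpha),
\end{equation}
where $g_i(\alpha)$ does not depend on $b$. The inner sum is a canonical function of $(\alpha,\gamma)$. So the left-hand side is $w$-definable on $\Omega\times V_i$.

For $\alpha\in\Delta_w$ and $b\in V_i\setminus\sigma(\alpha)$, the pair $(\alpha,b)$ lies in the dense relation. So $f(\alpha,\cdot)$ is constant on $V_i\setminus\sigma(\alpha)$. Any point and any two atoms occur in a common model, and (1) follows.

For (2), let $f$ be the indicator of incidence. Then $b\notin\sigma(\alpha)$ exactly when \eqref{design} takes its least value in the row $\alpha$.

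For (3), let $f(\alpha,b)$ be the number of $a\in\sigma(\alpha)$ such that $(\sigma(\alpha)\setminus\{a\})\cup\{b\}$ belongs to $\sigma(\Omega)$. By Lemma~\ref{local}, $f(\alpha,b)=d$ for some $b\in\Gamma_i\setminus\sigma(\alpha)$. By (1), this holds for all such $b$. So $\sigma(\Omega)$ is closed under replacing an atom by another atom of its class, and (3) follows.
\end{proof}

\subsection{The basic relations}
The \emph{type} of a set $I\subset\Gamma$ is the vector $(|I\cap\Gamma_1|,\dots,|I\cap\Gamma_p|)$.

\begin{lemma}\label{type}
The relation $r(\alpha,\beta)$ depends only on the type of $\sigma(\alpha)\cap\sigma(\beta)$.
\end{lemma}

\begin{proof}
We first show that $r(\alpha,\beta)$ depends only on $\alpha$ and $I=\sigma(\alpha)\cap\sigma(\beta)$. Call $(\alpha,\beta)$ \emph{typical} if $r(\alpha,\beta')=r(\alpha,\beta)$ for more than half of the points $\beta'$ with $\sigma(\alpha)\cap\sigma(\beta')=I$. It suffices to prove that all pairs are typical. This property is canonical, so it suffices to find one typical pair in each $s\in S$.

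Take a model and a point $\alpha\in\Delta_w$. Let $z$ be obtained from $w$ by fixing $\alpha$ and the $k$ elements of $\sigma(\alpha)$. The atoms of the points of $\Delta_z$ lie in the sets $V_{i,z}$. So Lemma~\ref{full}(3) gives
\begin{equation}\label{most}
V_{i,z}\subset\Gamma_i\setminus\sigma(\alpha),\qquad|V_{i,z}|\ge(1-\eta)|\Gamma_i|.
\end{equation}
By Lemma~\ref{full}(1), all atoms of $\Gamma_i\setminus\sigma(\alpha)$ contain the same number of points of $\alpha s$. Hence a random $\beta\in\alpha s$ has an atom outside $\sigma(\alpha)\cup\bigcup_iV_{i,z}$ with probability at most $k\eta<1$. Choose $\beta\in\alpha s$ with no such atom, and let $F$ be the fiber of $\X_z$ containing it.

By Lemma~\ref{full}(2), every $\beta'\in F$ lies in $\alpha s$, satisfies $\sigma(\alpha)\cap\sigma(\beta')=I$, and has its other atoms in the sets $V_{i,z}$. These sets are independent by Theorem~\ref{model}(1). By Lemma~\ref{chain} and \eqref{most}, $F$ contains a proportion at least $(1-\ell^2\eta)(1-k\eta)>1/2$ of all points $\beta'$ with $\sigma(\alpha)\cap\sigma(\beta')=I$. So $(\alpha,\beta)$ is typical.

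Thus $r(\alpha,\beta)=c(\alpha,I)$ for some function $c$. If $I\subset\sigma(\alpha)\cap\sigma(\alpha')$, choose $\beta$ such that $\sigma(\beta)$ meets each of $\sigma(\alpha)$ and $\sigma(\alpha')$ exactly in $I$. Then $c(\alpha,I)=c(\beta,I)^*=c(\alpha',I)$. So we may write $c(I)$ instead of $c(\alpha,I)$.

For $s\in S$ and a type $\tau$ with entries at most $d$, let $\nu_{s,\tau}(\gamma)$ be the number of $\beta\in\gamma s$ such that $\sigma(\gamma)\cap\sigma(\beta)$ has type $\tau$. By Lemma~\ref{full}(2), this function is constant on $\Delta_w$. The property that $\nu_{s,\tau}(\gamma)=\nu_{s,\tau}(\gamma')$ for all $s$ and $\tau$ is canonical. It holds on $\Delta_w^2$, which meets every basic relation. So each $\nu_{s,\tau}$ is constant on $\Omega$.

Up to a positive factor depending only on $\tau$, the number $\nu_{s,\tau}(\gamma)$ counts the sets $I\subset\sigma(\gamma)$ of type $\tau$ with $c(I)=s$. By Gottlieb's theorem, applied in each class, these counts determine the indicator function of $c(I)=s$ on the sets of type $\tau$. Since the counts are constant, so is the indicator function.
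\end{proof}

\begin{theorem}\label{cameron}
Under the assumption \eqref{H}, $\X$ is a Cameron scheme.
\end{theorem}

\begin{proof}
Let $H\le\sym(p)$ consist of the permutations that preserve the numbers $|\Gamma_i|$ and the map from types to basic relations given by Lemma~\ref{type}. Let $G$ be the group of permutations of $\Gamma$ that permute the classes by an element of $H$. By Lemmas~\ref{full}(3) and~\ref{type}, $G$ acts on $\Omega$ by automorphisms of $\X$.

Let $r(\alpha,\beta)=r(\alpha',\beta')$. Choose pencils $P_i$ naming atoms of $\Gamma_i$, for $i=1,\dots,p$. By (R1), there are pencils $P'_i$ such that $(\alpha,\beta,P_1,\dots,P_p)$ is conjugate to $(\alpha',\beta',P'_1,\dots,P'_p)$. Send $i$ to the index of the class containing $\St(P'_i)$. Class sizes and types relative to named classes are canonical. So this map is an element of $H$, and it takes the type of $\sigma(\alpha)\cap\sigma(\beta)$ to the type of $\sigma(\alpha')\cap\sigma(\beta')$. Hence some element of $G$ takes $(\alpha,\beta)$ to $(\alpha',\beta')$. Thus $\X=\inv(G)$.

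If $H$ were intransitive, agreement of $\sigma(\alpha)$ and $\sigma(\beta)$ on the classes in one $H$-orbit would be a nontrivial $G$-invariant equivalence relation. So $H$ is transitive. Therefore all classes have the same size $q\ge d/\eta>2d$, and $G=\sym(q)\wr H$.
\end{proof}

\section{The proofs of Theorems~\ref{main} and~\ref{dense}}\label{s7}

\subsection{Proof of Theorem~\ref{dense} and Corollary~\ref{anti}}
The maps $c_\lambda(\alpha)=r(\lambda,\alpha)$, $\lambda\in\Omega$, form a system of colorings. Its classes have size at most $n_{\max}$, and the classes of $c_\lambda$ are unions of fibers of $\X_\lambda$. So the theorem follows from Theorem~\ref{balanced} with $\eta=1-n_{\max}/n$. In an antisymmetric scheme $n_{\max}<n/2$, which gives the corollary.\qed

\subsection{Proof of Theorem~\ref{main}}
We first note that an $m$-regular scheme with a base $y$ of size at most $m-5$ is schurian. Indeed, let $r(\alpha,\beta)=r(\alpha',\beta')$. By (R1), the tuple $(\alpha,\beta,y)$ is conjugate to some tuple $(\alpha',\beta',y')$. The fission given by the first tuple is complete. So the bijection in (R2) is induced by a permutation of $\Omega$. This permutation is an automorphism of $\X$ taking $(\alpha,\beta)$ to $(\alpha',\beta')$.

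Since $b(\X)\le n$, choosing $C$ large settles all $n$ below any fixed constant. So let $n$ be large and $C\ge101$. If \eqref{H} holds, then $\X$ is a Cameron scheme by Theorem~\ref{cameron}, and hence is schurian.

Otherwise there is a tuple $y$ with $|y|\le\ell^{11}$ such that every fiber of $\X_y$ has fewer than $(1-\ell^{-4})n$ points. For each conjugate $y'$ of $y$, color each point by the fiber of $\X_y$ whose copy over $y'$ contains it. These colorings satisfy (C1) by (R2), and (C2) by (R3). By Theorem~\ref{balanced}, the classes of some $96\ell^7$ of them form a generalized base. The entries of the corresponding conjugates of $y$ therefore form a base of $\X$. Its size is at most $96\ell^{18}\le m-5$, so $\X$ is also schurian.\qed

\subsection{Proof of Corollaries~\ref{group} and~\ref{graph}}
The first corollary follows from Theorem~\ref{main}, because a schurian configuration is $m$-regular for all $m$.

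For the second, let $\X$ be the configuration produced by the algorithm of dimension $m=C\ell^{18}$. Its basic relations are the types of pairs of the digraph in the counting logic with $m+1$ variables \cite{CFI}. Substituting their defining formulas shows that $\X$ is $m$-regular. So $\X$ is schurian. It has the same automorphisms as the digraph, and the corollary follows.\qed

\begin{thebibliography}{99}

\bibitem{B81}
L.~Babai, \emph{On the order of uniprimitive permutation groups}, Ann. of Math. \textbf{113} (1981), 553--568.

\bibitem{B16}
L.~Babai, \emph{Graph isomorphism in quasipolynomial time}, arXiv:1512.03547.

\bibitem{B18}
L.~Babai, \emph{Group, graphs, algorithms: the graph isomorphism problem}, Proc. ICM 2018, vol.~IV, 3319--3336.

\bibitem{CFI}
J.-Y.~Cai, M.~F\"urer, N.~Immerman, \emph{An optimal lower bound on the number of variables for graph identification}, Combinatorica \textbf{12} (1992), 389--410.

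\bibitem{Ca}
P.~J.~Cameron, \emph{Finite permutation groups and finite simple groups}, Bull. London Math. Soc. \textbf{13} (1981), 1--22.

\bibitem{CP}
G.~Chen, I.~Ponomarenko, \emph{Coherent Configurations}, Central China Normal University Press, Wuhan, 2019.

\bibitem{Eb}
S.~Eberhard, \emph{Hamming sandwiches}, arXiv:2203.03687.

\bibitem{EP}
S.~Evdokimov, I.~Ponomarenko, \emph{On highly closed cellular algebras and highly closed isomorphisms}, Electron. J. Combin. \textbf{6} (1999), \#R18.

\bibitem{Go}
D.~H.~Gottlieb, \emph{A certain class of incidence matrices}, Proc. Amer. Math. Soc. \textbf{17} (1966), 1233--1237.

\bibitem{GN}
M.~Grohe, D.~Neuen, \emph{Isomorphism for tournaments of small twin width}, arXiv:2312.02048.

\bibitem{He}
H.~A.~Helfgott, \emph{Isomorphismes de graphes en temps quasi-polynomial}, Ast\'erisque \textbf{407} (2019), 135--182.

\bibitem{KV}
V.~A.~Kaimanovich, A.~M.~Vershik, \emph{Random walks on discrete groups: boundary and entropy}, Ann. Probab. \textbf{11} (1983), 457--490.

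\bibitem{Li}
M.~W.~Liebeck, \emph{On minimal degrees and base sizes of primitive permutation groups}, Arch. Math. \textbf{43} (1984), 11--15.

\bibitem{Pe}
G.~Petridis, \emph{New proofs of Pl\"unnecke-type estimates for product sets in groups}, Combinatorica \textbf{32} (2012), 721--733.

\bibitem{Po}
I.~Ponomarenko, \emph{Bases of schurian antisymmetric coherent configurations and isomorphism test for schurian tournaments}, arXiv:1108.5645.

\bibitem{SW}
X.~Sun, J.~Wilmes, \emph{Structure and automorphisms of primitive coherent configurations}, arXiv:1510.02195.

\bibitem{Tr}
J.~A.~Tropp, \emph{User-friendly tail bounds for sums of random matrices}, Found. Comput. Math. \textbf{12} (2012), 389--434.

\end{thebibliography}
\end{document}
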